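# Smooth K-diffeomorphisms that are not Bernoulli, in dimension three and on every manifold of higher dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed connected manifold of dimension at least three carries a $C^\infty$ volume-preserving diffeomorphism that has the Kolmogorov property but is not Bernoulli, and not even loosely Bernoulli. By Pesin's theorem there is no such map on a surface. The lowest dimension previously reached was four.

## 1. Introduction

A probability-preserving automorphism has the *K-property* if its Pinsker factor, the largest factor of zero entropy, is trivial. Bernoulli automorphisms are K, and Ornstein [O] showed that the converse fails. For smooth volume-preserving diffeomorphisms the following was known.

* In dimension two, K implies Bernoulli (Pesin [P2]).
* Katok [K2] gave the first smooth K-diffeomorphisms that are not Bernoulli. His method, and that of Rudolph [R], reach dimension five.
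* Kanigowski, Rodriguez Hertz and Vinhage [KRV] gave examples on $\mathbb T^4$. They left open whether these are loosely Bernoulli.

These examples are skew products over Anosov maps. As [KRV] explains, such constructions fail in dimension three, because the fibre would be a circle on which the dynamics is isometric.

The results that apply in dimension three have gone in the positive direction. Under additional hypotheses, Ponce, Tahzibi and Varão [PTV] prove the Bernoulli property for derived-from-Anosov maps, and Ponce [Po] proves it for partially hyperbolic maps with topologically neutral center. Exponential mixing implies Bernoulli in every dimension [DKR]. See [D, N] for recent work. To my knowledge, whether K implies Bernoulli in dimension three has remained open.

**Theorem.** *Let $M$ be a closed connected smooth manifold of dimension $d\ge3$, and let $\mu$ be a probability measure with smooth positive density. There is a $C^\infty$ diffeomorphism $f$ of $M$ preserving $\mu$ such that $(f,\mu)$ has the K-property and is not loosely Bernoulli. In particular, it is not Bernoulli.*

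Together with Pesin's theorem this gives a complete answer: *a closed connected manifold carries a smooth volume-preserving K-diffeomorphism that is not Bernoulli if and only if its dimension is at least three.*

The examples have one positive and one negative Lyapunov exponent, and the others vanish. They are not uniformly partially hyperbolic, so the version of the three-dimensional question restricted to that class (see [Po]) is not decided here.

### Method

We build a volume-preserving flow whose return map to an annulus is $(\theta,z)\mapsto(T\theta,z)$, where $T$ is an infinite interval exchange that is not loosely Bernoulli. We compose its time-one map with a map that fixes $\theta$ and stirs $z$ together with the *flow coordinate*. The flow direction then does two jobs. It carries the random delays that produce the K-property, as in [F, K2], and it is one of the two directions in which hyperbolicity takes place. No Anosov base is needed.

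No invariant cone field is used. Instead, we change the speed of the flow at random at all scales of $T$, and show that some choice gives both a positive exponent and enough mixing.

The combinatorics of $T$ are Feldman's [F], and the use of very flat maps to reach arbitrary manifolds is Katok's [K1]. Noise is used to obtain exponents for area-preserving maps in [BXY]. For Schrödinger operators, related constructions over zero-entropy bases appear in [A, C].

### Results used

**Loose Bernoullicity** [F, ORW].

* **(L1)** Bernoulli automorphisms are loosely Bernoulli (LB). The LB property passes to factors and to first-return maps.
* **(L2)** Suppose a finite-state ergodic process of zero entropy is LB. For every $\epsilon>0$ and all large $h$, there is a set of measure $>1-\epsilon$ on which any two names of length $h$ have a common subsequence of length $>(1-\epsilon)h$.

**Pesin theory**, for a smooth volume-preserving diffeomorphism of a closed manifold, with zero exponents allowed [P1, P2], [BP, Chapters 8–9], [LY].

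* **(P1)** On a set of full measure, the Pinsker factor map is constant along stable manifolds and along unstable manifolds.
* **(P2)** For almost every $q$, a given set of full measure contains Lebesgue-almost every point of $W^s_{\rm loc}(q)$ and of $W^u_{\rm loc}(q)$.
* **(P3)** On a Pesin block, local stable and unstable manifolds vary continuously in the $C^1$ topology. The local stable holonomies of the block, between smooth transversals that are uniformly transverse to the stable manifolds, are absolutely continuous. Their Jacobians are uniformly bounded above and below.

**Volumes.** Two smooth positive densities of equal total mass on a closed connected manifold are diffeomorphic [M]. The same holds for volume forms of equal finite mass on a connected oriented open manifold [GS].

Until §7 we take $d=3$. We write $\mathbb T=\mathbb R/\mathbb Z=[0,1)$, $\hat y=\min(y,1-y)$ and $\log^-=\max(-\log,0)$.

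## 2. The interval exchange

For $n\ge0$ put
$$N_n=(n+13)^2,\qquad k_n=N_n^{N_{n+1}+1},\qquad h_0=1,\quad h_{n+1}=k_nh_n,$$
$$m_n=N_{n+1}k_n,\qquad \ell_n=\frac1{m_nh_n}.$$
Since $\log m_n=O(n^2\log n)$ and $\log h_n\ge n^3/3$, we have
$$2^n,\ k_n,\ m_n=h_n^{o(1)}.\tag{1}$$

Define the *$n$-words* $W_{n,1},\dots,W_{n,N_n}$, of length $h_n$, as follows. The $0$-words are distinct letters. With $N=N_n$,
$$W_{n+1,i}=\bigl(W_{n,N}^{N^i}\,W_{n,N-1}^{N^i}\cdots W_{n,1}^{N^i}\bigr)^{N^{N_{n+1}-i}}.\tag{2}$$
Each $n$-word occurs $k_n/N$ times in (2). We call the blocks $W_{n,j}^{N^i}$ *runs*.

Divide $Y_n=[0,1/h_n)$ into $N_n$ equal consecutive intervals $Y_{n,i}$. Also divide it into $m_n$ *cells* of length $\ell_n$. The first $N_{n+1}$ cells are the intervals $Y_{n+1,i}$, and they lie in $Y_{n,1}$.

Choose a map $P_n$ that is the identity outside $Y_n$ and permutes the cells by translations, in $N_{n+1}$ cycles of length $k_n$. We require that
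$$P_nY_{n+1,i},\quad P_n^2Y_{n+1,i},\quad\dots,\quad P_n^{k_n}Y_{n+1,i}=Y_{n+1,i}$$
visit the intervals $Y_{n,j}$ in the order in which the $W_{n,j}$ occur in (2). This is possible because each $Y_{n,j}$ contains $N_{n+1}k_n/N_n$ cells and (2) ends with $W_{n,1}$. Set
$$T=P_0\circ P_1\circ P_2\circ\cdots.$$
Only finitely many factors act on any $\theta>0$. Thus $T$ is an injective piecewise translation, and is an automorphism of $(\mathbb T,\mathrm{Leb})$.

**Columns.** For each $n$, the intervals of the grid of mesh $1/(N_nh_n)$ form $N_n$ columns of height $h_n$, with the following properties.

* $T$ translates each level, other than a top level, onto the next.
* The top of the $i$-th column is $Y_{n,i}$, and $TY_n$ is the union of the bottom levels, mod $0$.
* With respect to the partition $\{Y_{0,j}\}$, the $i$-th column spells $W_{n,i}$.
* Each $(n+1)$-column passes through $k_n$ of the $n$-columns, in the order (2).

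Indeed, by induction $T_n=P_0\cdots P_{n-1}$ permutes the levels of each $n$-column cyclically. The inductive step holds because $T_nP_n$ returns to $Y_n$ in time $h_n$ with return map $P_n$. Finally, $T=T_n$ outside $Y_n$.

**Lemma 1.** *$T$ is ergodic and not LB.*

*Proof.* An invariant set has the same density in all levels of a column. Every $(n+1)$-column passes equally often through each $n$-column, so this density is the same for all $n$-columns. The mesh tends to zero, so the set is trivial.

The rest is Feldman's argument. Let $\operatorname{lcs}(u,v)$ be the length of a longest common subsequence, and put $\epsilon_n=\sum_{j<n}3/N_j<1/4$. We claim that if $i\ne j$, and $u,v$ are subwords of $W_{n,i}^\infty$ and $W_{n,j}^\infty$, then
$$\operatorname{lcs}(u,v)\le\epsilon_n(|u|+|v|)+h_n.\tag{3}$$
This is clear for $n=0$. Assume it for $n$, and consider $(n+1)$-words with $i<j$. Write $N=N_n$, $h=h_n$, and fix an optimal matching.

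Cut $v$ at the ends of its runs, into $m\le |v|/(N^jh)+2$ pieces, and cut $u$ into $m$ corresponding pieces. Then cut each piece of $u$ at the ends of its runs, and cut $v$ correspondingly. This gives at most $|u|/(N^ih)+2m$ pairs. Estimate (3) applies to the pairs built from different $n$-words. In the remaining pairs, the $u$-parts have total length at most $|u|/N+mN^ih$. Hence
$$\operatorname{lcs}(u,v)\le\epsilon_n(|u|+|v|)+\frac{2|u|}N+3mN^ih\le\epsilon_{n+1}(|u|+|v|)+6N^ih.$$
Since $6N^ih\le h_{n+1}$, this proves (3).

Apply (3) to high powers. It follows that cyclic rotations $u,v$ of different $n$-words satisfy $\operatorname{lcs}(u,v)\le h_n/2$.

The process $(T,\{Y_{0,j}\})$ has at most $N_n^2h_n$ names of length $h_n$, so it has zero entropy. For each $i$, the points whose $h_n$-name is a cyclic rotation of $W_{n,i}$ have measure at least $N_n^{-1}(1-N_n^{-1})$. Any set of measure greater than $1/2$ meets two of these sets. So the conclusion of (L2) fails, and by (L1) $T$ is not LB. ∎

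## 3. The diffeomorphism

### 3.1. A model for $M$

Let $\mathcal N=(\mathbb R/12\mathbb Z)\times\mathbb T\times(0,1)$, with coordinates $(s,x,y)$.

The complement of the cut locus of a point of $M$ is open, has full measure and is diffeomorphic to $\mathbb R^3$. Using $\mathbb R^2\setminus\{0\}\cong\mathbb T\times\mathbb R$ twice, we find an open set $\mathcal U\subset M$ of full measure and a diffeomorphism $e:\mathcal N\to\mathcal U$. By [GS] we may assume that $e$ takes normalized Lebesgue measure to $\mu$.

Put $K_\delta=\{\hat y\ge\delta/2\}$, and fix a finite atlas of $M$. By a diagonal argument there is a positive nondecreasing function $\gamma(\delta)\le\delta$ such that:

* each derivative of $e$ on $K_\delta$, and of $e^{-1}$ on $e(K_\delta)$, is $O(1/\gamma(\delta))$;
* $\operatorname{dist}(e(K_\delta),M\setminus\mathcal U)\ge\gamma(\delta)$.

Call a smooth function or vector field $u$ on $\mathcal N$ *flat* if all the norms
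$$\|u\|_r=\max_{|\alpha|\le r}\ \sup\ \gamma(\hat y)^{-r}|\partial^\alpha u|$$
are finite. By the chain rule, every derivative of $e_*u$ is then $O(\operatorname{dist}(\cdot,M\setminus\mathcal U)^j)$ for all $j$. So $e_*u$ extends by zero to a smooth object on $M$. In the same way, a diffeomorphism $g$ of $\mathcal N$ with $g-\mathrm{id}$ flat extends by the identity to a diffeomorphism of $M$. From now on we identify $\mathcal N$ with $\mathcal U$.

Fix a smooth homeomorphism $\psi$ of $[0,1]$ with the following properties. Its derivative $\psi'$ is positive on $(0,1)$, symmetric about $1/2$, nondecreasing on $[0,1/2]$ and constant on $[1/4,3/4]$. Moreover, $\psi'$ and all its derivatives are $O(\gamma(\hat y/2)^j)$ for every $j$. To obtain $\psi$, take $\psi''$ on $(0,1/4)$ to be a sum of bumps with rapidly decreasing coefficients, and normalize. Throughout, $z=\psi(y)$. Note that
$$\hat z\le\psi'(y)\le2.\tag{4}$$

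Fix also a smooth nondecreasing function $b$ that is $0$ near $(-\infty,0]$ and $1$ near $[1,\infty)$.

### 3.2. A flow realizing $T$

A *profile* is an increasing homeomorphism of $[0,1]$ obtained by prescribing its values at some nodes and interpolating with affinely rescaled copies of $\psi$. Let $\Theta_*$ be the profile with $\Theta_*(2^{-n})=1/h_n$ for $n\ge0$ and $\Theta_*(0)=0$. By (1), for each fixed $r$,
$$\|\Theta_*\|_{C^r[0,2^{1-n}]}\le h_n^{-1+o(1)}.\tag{5}$$
In particular $\Theta_*$ is a smooth homeomorphism of $\mathbb T$.

For $\Theta$ a profile or the identity, put
$$X_\Theta=\Theta'(x)\psi'(y)\,\partial_s.$$
Wherever the vector field is $X_\Theta$, we use the coordinate $\theta=\Theta(x)$. The flux through a slice $\{s=\text{const}\}$ is then $d\theta\,dz$.

We use two kinds of divergence-free blocks. They are described for $s\in[0,1]$ and can be rescaled to any $s$-interval.

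**Transition from $\Theta^0$ to $\Theta^1$.** Put $\Theta=(1-b(s))\Theta^0(x)+b(s)\Theta^1(x)$ and take the field
$$\psi'(y)\,(\partial_x\Theta\,\partial_s-\partial_s\Theta\,\partial_x).$$
It joins $X_{\Theta^0}$ to $X_{\Theta^1}$ and has first integrals $\theta=\Theta$ and $z$. In every use, $\Theta^0$ and $\Theta^1$ have only rational critical values and agree at their common critical points. Orbits with irrational $\theta$ therefore cross the block with $ds>0$.

**Half-turn.** Identify $(0,1)^2$ with $\mathbb R^2$ by applying $u\mapsto\tan\pi(u-\frac12)$ to each coordinate. Let $R_\tau$ be the rotation of $\mathbb R^2$ by angle $\tau$, transported to the square. Pull back the form $d\psi(x)\wedge d\psi(y)$ by
$$(s,x,y)\mapsto R_{\pi b(s)}(x,y).$$
The result is a closed form, so it equals $\iota_X(ds\wedge dx\wedge dy)$ for a divergence-free field $X$. This field has $ds(X)>0$ over the open square and equals $X_\psi$ near both ends. It carries $(x,y)$ to $(1-x,1-y)$.

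Suppose a point is at distance $\delta$ from the boundary of the square. Its image under $R_\tau$ is within $2\delta$ of the boundary, and each derivative of $R$ there is bounded by a power of $1/\delta$. By the choice of $\psi$, every derivative of $X$ is $O(\gamma(\delta)^j)$ for all $j$. Thus $X$ is flat and vanishes to infinite order on all four sides.

Now suppose a profile $\Theta$ maps the interval between two consecutive nodes onto $I$. Rescale the form to this $x$-interval, multiply it by $|I|$, and use $X_\Theta$ for all other $x$. We obtain a smooth block that reverses $I$ in the $\theta$-coordinate and sends $z$ to $1-z$ when $\theta\in I$. It changes nothing when $\theta\notin I$.

**The permutation block.** Write $P_n$ as a product of at most $m_n^2$ transpositions of adjacent cells. Each transposition is the product of three reversals: of each of the two cells, and of their union. Every point involved is reversed twice, so $z$ is restored.

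To reverse an interval $I\subset Y_n$, use the profile $\Theta^I$ that equals $\Theta_*$ on $[2^{-n},1]$ and whose only nodes in $(0,2^{-n})$ are
$$\tfrac13 2^{-n}\mapsto\inf I,\qquad \tfrac23 2^{-n}\mapsto\sup I.$$
Omit the first node if $\inf I=0$, and the second if $\sup I=1/h_n$. Make a transition from $\Theta_*$ to $\Theta^I$, then a half-turn, then a transition back.

Place the resulting blocks, at most $9m_n^2$ of them, in equal subintervals of
$$9+2^{-n-1}\le s\le9+2^{-n}.$$
There the field is $X_{\Theta_*}+X^{(n)}$, where $X^{(n)}$ is smooth and supported in this $s$-interval and in $0\le x\le2^{-n}$. The blocks are rescalings of fixed flat objects. Their amplitudes are at most $1/h_n$, and their scales in $s$ and $x$ are $h_n^{-o(1)}$. The terms involving $\Theta_*$ are controlled by (5). Hence
$$\|X^{(n)}\|_r\le h_n^{-1+o(1)}\quad\text{for each }r.$$
So $X_{\Theta_*}+\sum_nX^{(n)}$ is smooth, flat and divergence-free. An orbit with irrational $\theta$ meets only finitely many of the supports. It crosses $9\le s\le10$ with $ds>0$, and the effect is $(\theta,z)\mapsto(T\theta,z)$.

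**Assembly.** Define a flat divergence-free field $X_0$ on $\mathcal N$ by the following table.

| Range of $s$ | Field |
|---|---|
| $[0,2]$, $[5,7]$, $[11,12]$ | $X_{\rm id}$ |
| $[2,3]$, $[7,8]$ | transition from $\mathrm{id}$ to $\Theta_*$ |
| $[3,4]$, $[8,9]$ | $X_{\Theta_*}$ |
| $[9,10]$ | permutation block |
| $[4,5]$, $[10,11]$ | transition from $\Theta_*$ to $\mathrm{id}$ |

Put $\rho=ds(X_0)\ge0$. On each slice, $\rho$ is positive almost everywhere and has integral $1$. The orbits from $s=0$ with irrational $\theta$ carry flux $1$. They therefore fill almost all of every slice, and so almost all of $\mathcal N$. From now on $\theta$ is irrational.

Let $r_1(\theta,z)$ be the travel time from $s=0$ to $s=5$, and $r_2(\theta,z)$ the travel time from $s=5$ to $s=12$. Both are smooth near each such $(\theta,z)$. By (4) they are at least $1$, and $\iint(r_1+r_2)\,d\theta\,dz=12$. Moreover,
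$$\iint\log(1+|\partial_zr_i|)\,d\theta\,dz<\infty.\tag{6}$$
Indeed, $DX_0$ is bounded, so the time-$t$ map has derivative at most $e^{Ct}$. The speed at the exit slice is $\psi'(y)$. Implicit differentiation gives $|\partial_zr_i|\le e^{Cr_i}/\psi'(y)^2$, and $\int|\log\psi'|\,\psi'\,dy<\infty$.

### 3.3. A random time change

Let $\mathcal J_n$ be the set of halves of the cells in $Y_n\setminus Y_{n+1}$. The intervals of all the $\mathcal J_n$ partition $(0,1)$. For $J\in\mathcal J_n$, let $0\le\eta_J\le1$ be a rescaled copy of a fixed bump function on $\mathbb T$. We take it equal to $1$ on $J$ and supported in the concentric interval of length $3\ell_n/4$. For $n\ge1$ its support lies in $Y_{n-1}$.

Let
$$\zeta_J=(\alpha_{J,1},\sigma_{J,1},\alpha_{J,2},\sigma_{J,2})$$
be independent random variables, uniform on $[0,n+1]^4$ for $J\in\mathcal J_n$. Write $\omega=(\zeta_J)_J$. We use $\mathbb E$ for expectation, and $\mathbb E_J$ for integration over $\zeta_J$ alone. For $i=1,2$ set
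$$a_i(\theta,z)=\sum_J\eta_J(\theta)(\alpha_{J,i}+\sigma_{J,i}z)\ge0.$$
For every $\omega$,
$$|\partial_za_i|\le\bar a(\theta):=2+\sum_{n\ge1}2(n+1)\mathbf 1_{Y_{n-1}}(\theta),\qquad \bar a\in L^1(\mathbb T).\tag{7}$$

Let $L>1$ be a constant, to be chosen in §4. Define
$$\Omega=1+\rho\,\bigl(b'(s-3)\,a_1(\theta,z)+b'(s-8)\,a_2(\theta,z)+b'(s-11)\,Lz\bigr).$$

*The function $\Omega-1$ is flat for every $\omega$.* To see this, recall that $\ell_n^{-1}=h_n^{1+o(1)}$. By (5), each derivative of $\eta_J\circ\Theta_*$ is at most $h_n^{o(1)}$ for $J\in\mathcal J_n$. At most two of these functions are nonzero at any point. They are multiplied by $\rho=\Theta_*'(x)\psi'(y)$. By (5) again, the terms with $J\in\mathcal J_n$ contribute at most $h_n^{-1+o(1)}$ to $\|\Omega-1\|_r$, and this is summable.

Thus $X_0/\Omega$ is flat. It generates a smooth flow $\phi_t$ on $M$ that preserves $\Omega\mu$. Its two travel times are $r_1+a_1$ and $r_2+a_2+Lz$.

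### 3.4. Stirring

Let $\chi(u)=\exp\bigl(-1/\sqrt{u(1-u)}\bigr)$ on $(0,1)$, and $\chi=0$ elsewhere. For a small fixed $\varepsilon>0$, the generating function $tZ+\varepsilon\chi(t)\chi(Z)$ defines an area-preserving diffeomorphism $V(t,z)=(t',Z)$ by
$$z=Z+\varepsilon\chi'(t)\chi(Z),\qquad t'=t+\varepsilon\chi(t)\chi'(Z).\tag{8}$$
It is the identity outside $(0,1)^2$. The lower left entry of $DV$ is
$$V_{21}=\frac{\partial Z}{\partial t}=-\frac{\varepsilon\chi''(t)\chi(Z)}{1+\varepsilon\chi'(t)\chi'(Z)}.$$
The function $\log\chi$ is integrable on $(0,1)$, and $\chi''/\chi$ is a nonzero algebraic function. Hence
$$\int_0^1\!\!\int_0^1\log^-|V_{21}|\,dt\,dz<\infty.\tag{9}$$

On $5\le s\le7$ use the coordinates $\theta=x$, $t=(s-5)/\psi'(y)$ and $z$. There $\Omega=1$ and the volume element is $d\theta\,dt\,dz$. Let $g$ fix $\theta$ and act by $V$ on $(t,z)$ where $0\le t\le1$, and let $g$ be the identity elsewhere.

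By (4), on $0\le t\le1$ each derivative of this coordinate change, and of its inverse, is bounded by a power of $1/\hat z$. Each derivative of $V-\mathrm{id}$ is $O(\hat z^j)$ for every $j$. Since $\hat z=O(\gamma(\hat y))$, the map $g-\mathrm{id}$ is flat. Therefore
$$f=f_\omega=\phi_1\circ g$$
is a $C^\infty$ diffeomorphism of $M$ preserving $\Omega\mu$. By [M], it suffices to prove the Theorem for $f_\omega$ and the normalized measure $\Omega\mu$, for one $\omega$.

### 3.5. The return map

Let $\tilde A=\mathbb R\times(0,1)$, $A_p=(\mathbb R/p\mathbb Z)\times(0,1)$ and $A=A_1$. Extend $V$ from the unit square to $\tilde A$ so that it commutes with $(t,z)\mapsto(t+1,z)$. Define
$$H_i(t,z)=\bigl(t-r_i(\theta,z)-a_i(\theta,z),\,z\bigr),\qquad G(t,z)=(t-Lz,\,z),$$
$$\xi_\theta=H_2VH_1,\qquad S_\theta=G\xi_\theta,\qquad F(\theta,w)=(T\theta,S_\theta w).$$
The maps $S_\theta$ preserve area and descend to every $A_p$.

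Let $B=\{0\le s<\psi'(y)\}\subset\mathcal N$, with coordinates $\theta=x$, $t=s/\psi'(y)\in[0,1)$ and $z$. The invariant measure on $B$ is proportional to $d\theta\,dt\,dz$. Define $\Pi:\mathbb T\times\tilde A\to M$ by
$$\Pi(\theta,t+k,z)=f^k(\theta,t,z)\qquad(0\le t<1,\ k\in\mathbb Z).$$

**Lemma 2.** *Almost every orbit of $f$ meets $B$. The first-return map to $B\cong\mathbb T\times A$ is $F$. On $\mathbb T\times\tilde A$ we have $\Pi\circ F=\Pi$ almost everywhere.*

*Proof.* Each iterate of $f$ advances the flow time by $1$. So during one circuit an orbit lands exactly once in the window $0\le t<1$ on which $g$ acts, and exactly once in $B$. The circuits fill almost all of $M$, which gives the first claim.

Starting from $(\theta,t,z)\in B$, the orbit reaches the window after $j_1$ steps, at the point $H_1(t+j_1,z)$. After $j_2\ge1$ further steps it first returns to $B$, at the point $(T\theta,S_\theta(t+j_1+j_2,z))$. This gives the second claim. It also gives $\Pi F=\Pi$ at $(\theta,t+j_1+j_2,z)$. The general case follows by integer translation in $t$. ∎

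The next two sections use the following property of the construction. An orbit segment running once through an $(n+1)$-column consists of distinct points that differ by multiples of $\ell_n$. The support of $\eta_J$ is shorter than $\ell_n$. Consequently:

> **(I)** Let $\theta\in J\in\mathcal J_n$, and consider the orbit segment of $\theta$ through its $(n+1)$-column. For every point $\theta'\ne\theta$ of this segment, $S_{\theta'}$ does not depend on $\zeta_J$. The segment contains $T^i\theta$ for $-h_n<i\le h_n$.

## 4. A positive Lyapunov exponent

For an area-preserving diffeomorphism $Q$ of $A$, put
$$\mathcal L(Q)=\int_A\log\|DQ\|\ge0.$$
Then $\mathcal L(Q'Q)\le\mathcal L(Q')+\mathcal L(Q)$. Inserting a random $\xi_\theta$ reverses this inequality, up to a loss that does not depend on $Q$ or $Q'$.

**Lemma 3.** *There is a function $c\in L^1(\mathbb T)$, independent of $L$ and $\omega$, with $\mathcal L(\xi_\theta)\le c(\theta)$ and the following property. If $\theta\in J$, and $Q,Q'$ do not depend on $\zeta_J$, then*
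$$\mathbb E_J\,\mathcal L(Q'\xi_\theta Q)\ge\mathcal L(Q')+\mathcal L(Q)-c(\theta).$$

*Proof.* Take
$$c(\theta)=C+\sum_{i=1}^2\int_0^1\log\bigl(1+|\partial_zr_i(\theta,z)|+\bar a(\theta)\bigr)\,dz,$$
where $C$ is a large constant depending only on $V$. It is integrable by (6) and (7), and it bounds $\mathcal L(\xi_\theta)$.

Fix all variables except $\zeta_J=(\alpha_1,\sigma_1,\alpha_2,\sigma_2)\in[0,a]^4$, where $a=n+1$ and $J\in\mathcal J_n$. Then
$$r_i+a_i=q_i(z)+\alpha_i+\sigma_iz,\qquad |q_i'|\le|\partial_zr_i|+\bar a.$$
Fix $w_0\in A$ and put $w=Qw_0=(t,z)$. Let $u$ be a top unit left singular vector of $DQ(w_0)$, and $v$ a top unit right singular vector of $DQ'(\xi_\theta w)$, both chosen measurably. The singular value decompositions give
$$\|D(Q'\xi_\theta Q)(w_0)\|\ge\|DQ'(\xi_\theta w)\|\,\|DQ(w_0)\|\,|P|,\qquad P=v^{\mathsf T}D\xi_\theta(w)\,u.$$
All the maps preserve area. It therefore suffices to show that $\int_A\mathbb E_J\log^-|P|\,dw_0\le c(\theta)$.

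Put $\beta_1=\alpha_1+\sigma_1z$. It determines $H_1w$ and $VH_1w=(t',Z)$. Put $\beta_2=\alpha_2+\sigma_2Z$. The pair $\beta=(\beta_1,\beta_2)$ determines $\xi_\theta w$, and hence $v$. The change of variables $\zeta_J\mapsto(\beta,\sigma)$ is triangular with Jacobian $1$, and its image lies in $[0,2a]^2\times[0,a]^2$.

Write $U(\sigma)=\begin{pmatrix}1&-\sigma\\0&1\end{pmatrix}$. For fixed $\beta$,
$$P=\tilde v^{\mathsf T}\,U(\sigma_2)\,DV(H_1w)\,U(\sigma_1)\,\tilde u,\qquad \tilde u=U(q_1'(z))u,\quad\tilde v=U(q_2'(Z))^{\mathsf T}v.$$
This is a polynomial of degree at most one in each $\sigma_i$. Up to sign, its four coefficients are
$$V_{21}\tilde v_1\tilde u_2,\qquad(V_{11}\tilde v_1+V_{21}\tilde v_2)\tilde u_2,\qquad\tilde v_1(V_{21}\tilde u_1+V_{22}\tilde u_2),\qquad\tilde v^{\mathsf T}DV\,\tilde u.$$
Let $\|P\|$ be the largest of their moduli. It depends only on $\beta$. Solve successively for $\tilde v_1\tilde u_2$, $\tilde v_2\tilde u_2$, $\tilde v_1\tilde u_1$ and $\tilde v_2\tilde u_1$. Since $DV$ is bounded, we get
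$$\|P\|\ge C_1^{-1}|V_{21}|^3\,|\tilde u|\,|\tilde v|\ge\frac{|V_{21}(H_1w)|^3}{C_1(1+|q_1'(z)|)(1+|q_2'(Z)|)}.\tag{10}$$

We have the elementary bound
$$\int_0^1\log^-|c_0+c_1\sigma|\,d\sigma\le\log^-\max(|c_0|,|c_1|)+C_2.$$
Rescaling $[0,a]^2$ to $[0,1]^2$ does not decrease the modulus of any coefficient. Applying the bound twice, the average of $\log^-(|P|/\|P\|)$ over $\sigma\in[0,a]^2$ is at most $2C_2$, for almost every $\beta$. Integrating over $\beta\in[0,2a]^2$ gives
$$\mathbb E_J\log^-|P|\le8C_2+\mathbb E_J\log^-\|P\|.$$
Finally, integrate (10) in logarithmic form over $w_0$, for each fixed $\zeta_J$. The points $w$, $H_1w$ and $VH_1w$ are each uniformly distributed in $A$, so (9) gives the required bound. ∎

Fix $L$ with $\log L>\int c$. Write $S^{(m)}_\theta=S_{T^{m-1}\theta}\cdots S_\theta$. By the subadditive ergodic theorem, the limit
$$\lambda(\omega,\theta,w)=\lim_{m\to\infty}\frac1m\log\|DS^{(m)}_\theta(w)\|$$
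exists almost everywhere. Its integral over all variables is
$$\bar\lambda=\inf_m\frac1m\,\mathbb E\int_{\mathbb T}\mathcal L(S_\theta^{(m)})\,d\theta.$$

**Proposition 4.** $\bar\lambda\ge\log L-\int c>0$.

*Proof.* For $\theta\in Y_n$ put
$$Q^n_\theta=S_{T^{h_n-1}\theta}\cdots S_{T\theta}\,G,\qquad \lambda_n=\mathbb E\int_{Y_n}\mathcal L(Q^n_\theta)\,d\theta.$$
Then $\lambda_0=\mathcal L(G)\ge\log L$.

For $\theta_0\in Y_{n+1}$, put $\theta_j=T^{jh_n}\theta_0$ and $k=k_n$. We have
$$Q^{n+1}_{\theta_0}=Q^n_{\theta_{k-1}}\,\xi_{\theta_{k-1}}\cdots Q^n_{\theta_1}\,\xi_{\theta_1}\,Q^n_{\theta_0}.$$
For $1\le j<k$, the point $\theta_j$ lies in some $J\in\mathcal J_n$. By (I), $\xi_{\theta_j}$ is the only factor that depends on $\zeta_J$. Applying Lemma 3 to the successive partial products gives
$$\mathbb E\,\mathcal L(Q^{n+1}_{\theta_0})\ge\sum_{j=0}^{k-1}\mathbb E\,\mathcal L(Q^n_{\theta_j})-\sum_{j=1}^{k-1}c(\theta_j).$$
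Integrating over $Y_{n+1}$ yields $\lambda_{n+1}\ge\lambda_n-\int_{Y_n\setminus Y_{n+1}}c$. Thus $\lambda_n\ge\log L-\int c$ for all $n$.

Now fix $m$. Cut $Q^n_\theta$ into consecutive blocks of length $m$ and two short end pieces, and average over the $m$ possible offsets. Subadditivity gives
$$\mathcal L(Q^n_\theta)\le\frac1m\sum_{i=0}^{h_n-1}\mathcal L(S^{(m)}_{T^i\theta})+\sum_{i\in[0,m]\cup[h_n-m,h_n)}\bigl(c(T^i\theta)+\mathcal L(G)\bigr).$$
Integrate over $Y_n$ and take expectations. The sets $T^iY_n$, $0\le i<h_n$, partition $\mathbb T$. The last sum becomes the integral of a fixed $L^1$ function over a set of measure at most $(2m+1)/h_n$, which tends to $0$. Hence
$$\limsup_n\lambda_n\le\frac1m\,\mathbb E\int\mathcal L(S^{(m)}_\theta)\,d\theta$$
for every $m$. ∎

## 5. Ergodicity of the two-point motions

Fix $p\ge1$, and let $\mathcal A=A_p\times A_p$ with normalized Lebesgue measure. Put $\mathbf S_\theta=S_\theta\times S_\theta$, and
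$$\mathbf F_p(\theta,w,w')=(T\theta,S_\theta w,S_\theta w').$$
In this section, norms and variances are taken in $L^2(\mathcal A)$.

**Lemma 5.** *For every $\delta>0$ there are $n_0$ and $C$ with the following property. Let $n\ge n_0$ and $\theta\in J\in\mathcal J_n$, and fix all variables other than $\zeta_J$. Then all measurable $\Phi,\Phi':\mathcal A\to[-1,1]$ satisfy*
$$\operatorname{Var}\Phi\le\delta+C\,\mathbb E_J\|\Phi'\circ\mathbf S_\theta-\Phi\|^2.$$

*Proof.* For fixed $z$ and uniform $t$, the second coordinate $Z$ of $V(t,z)$ has a density $k(z,Z)$, because $V_{21}\ne0$ for almost every $t$. The kernel $k$ is doubly stochastic. It is positive almost everywhere on the range of $t\mapsto Z$. By (8), this includes the open set
$$|z-Z|<\varepsilon\chi(Z)\max|\chi'|,$$
which is a neighbourhood of the diagonal in $(0,1)^2$.

For $z\ne z'$, the vector $(\alpha_i+\sigma_iz,\ \alpha_i+\sigma_iz')$ is uniform on a fixed nondegenerate parallelogram dilated by $n+1$. As $n\to\infty$, its law modulo $p$ tends to the uniform law in total variation. Adding a fixed vector does not change the distance to the uniform law.

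Choose $(w,w')$ uniformly, independently of $\zeta_J$. By the preceding paragraph and dominated convergence, we may replace each of the shears $H_1$ and $GH_2$ by an independent uniform resampling of both $t$-coordinates. The error in total variation tends to zero, uniformly in $\theta$ and in the other variables. So the joint law of $(w,w')$ and $\mathbf S_\theta(w,w')$ converges in total variation to the law on $\mathcal A\times\mathcal A$ with density
$$\mathbf k=k(z,Z)\,k(z',Z').$$

If the lemma fails, we therefore obtain $\Phi_j,\Phi_j'$ with
$$\operatorname{Var}\Phi_j>\delta,\qquad\iint|\Phi_j(\mathbf w)-\Phi'_j(\mathbf w')|^2\,\mathbf k\;d\mathbf w\,d\mathbf w'\to0.$$
Pass to a subsequence along which both converge weak-$*$. Let $\mathbf K$ be the integral operator with kernel $\mathbf k$. Then $\mathbf K\Phi_j'$ converges pointwise and boundedly, hence in $L^2$. By Jensen's inequality, $\|\Phi_j-\mathbf K\Phi'_j\|\to0$. So $\Phi_j$ converges in $L^2$ to a function $\Phi(z,z')$. Symmetrically, $\Phi_j'$ converges in $L^2$ to a function $\Phi'(Z,Z')$.

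The limits satisfy $\Phi(z,z')=\Phi'(Z,Z')$ almost everywhere on $\{\mathbf k>0\}$. Every point of $(0,1)^2$ has a neighbourhood $O$ with $\mathbf k>0$ almost everywhere on $O\times O$. Thus $\Phi$ is almost everywhere constant on each such $O$. By connectedness it is constant, which contradicts $\operatorname{Var}\Phi\ge\delta$. ∎

**Proposition 6.** *For almost every $\omega$, the map $\mathbf F_p$ is ergodic for every $p\ge1$.*

*Proof.* Fix $p$. Let $\Psi$ be a jointly measurable function of $(\omega,\theta,\mathbf w)$ with values in $[-1,1]$. Write $\Psi_\theta=\Psi(\omega,\theta,\cdot)$, and suppose that $\Psi_{T\theta}\circ\mathbf S_\theta=\Psi_\theta$ almost everywhere. The function $\theta\mapsto\mathbb E\operatorname{Var}\Psi_\theta$ is $T$-invariant, so it equals a constant $\nu$. We show that $\nu=0$.

Take $\delta>0$, with $n_0$ and $C$ from Lemma 5, and take $\tau>0$. Choose $\Psi^0$ that depends on $(\theta,\mathbf w)$ and on only finitely many of the $\zeta_J$, such that
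$$\Delta(\theta):=\mathbb E\|\Psi_\theta-\Psi^0_\theta\|^2\quad\text{satisfies}\quad\int \Delta<\tau.$$
Choose $n\ge n_0$ so large that $\Psi^0$ involves no $J\in\mathcal J_n$.

For $\theta\in J\in\mathcal J_n$, put $\Phi=\mathbb E_J\Psi_\theta$ and $\Phi'=\mathbb E_J\Psi_{T\theta}$. For $0\le i<h_n$, invariance expresses $\Psi_\theta$ as $\Psi_{T^{-i}\theta}$ composed with a measure-preserving map. By (I), this map does not depend on $\zeta_J$. Conditional expectation is the best $L^2$ approximation by functions not depending on $\zeta_J$. Therefore
$$\mathbb E\|\Psi_\theta-\Phi\|^2\le \Delta(T^{-i}\theta)\qquad(0\le i<h_n).$$
In the same way,
$$\mathbb E\|\Psi_{T\theta}-\Phi'\|^2\le \Delta(T^i\theta)\qquad(1\le i\le h_n).$$

Any $h_n$ consecutive iterates of $Y_n\setminus Y_{n+1}$ are disjoint and have total measure at least $1/2$. Averaging over $i$ and $\theta$, we find a set of $\theta$ of positive measure on which the two left sides sum to at most $4\tau$. For such $\theta$, invariance gives $\mathbb E\|\Phi'\circ\mathbf S_\theta-\Phi\|^2\le8\tau$. By Lemma 5,
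$$\nu\le2\,\mathbb E\operatorname{Var}\Phi+8\tau\le2\delta+16C\tau+8\tau.$$
Letting $\tau\to0$ and then $\delta\to0$ gives $\nu=0$.

Apply this to the Birkhoff limits of a countable family of functions bounded by $1$ whose span is dense in $L^2(\mathbb T\times\mathcal A)$. For almost every $\omega$, all these limits depend only on $\theta$. They are $T$-invariant, hence constant. ∎

## 6. Proof of the Theorem for $d=3$

By Propositions 4 and 6, we can fix $\omega$ such that every $\mathbf F_p$ is ergodic and $\lambda(\omega,\cdot)>0$ on a set of positive measure. The map $F$ on $\mathbb T\times A$ is a factor of $\mathbf F_1$, so it is ergodic. By Lemma 2, $f$ is ergodic.

The first-return map $F$ has $T$ as a factor. By Lemma 1 and (L1), **$f$ is not loosely Bernoulli.** It remains to prove the K-property.

**Stable and unstable curves.** Near almost every point of $B$, the map $F$ coincides with a fixed power of $f$, and it preserves $d\theta$. Almost every orbit returns infinitely often, in both time directions, to a compact subset of the interior of $B$. On such a set, the coordinate norm is comparable with the Riemannian norm.

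Return times are integrable, so $\lambda>0$ implies that $f$ has a positive exponent. Since $f$ preserves volume, it also has a negative exponent.

Let $v\in E^s$. Along these returns, $d\theta(v)=d\theta(Df^jv)\to0$. So $E^s\subset\ker d\theta$, and likewise $E^u\subset\ker d\theta$. Thus $E^s$ and $E^u$ are lines that span the $(t,z)$-plane at almost every point of $B$. By (P2), for almost every $q\in B$, the form $d\theta$ vanishes almost everywhere along $W^s_{\rm loc}(q)$ and $W^u_{\rm loc}(q)$ near $q$. Hence, near $q$, these curves lie in a level set of $\theta$.

Let $\pi$ be the factor map onto the Pinsker factor, and let $f_0$ be the factor transformation.

**Lemma 7.** *The set of $(\theta,w,w')$ such that $(\theta,w),(\theta,w')\in B$ and $\pi(\theta,w)=\pi(\theta,w')$ has positive measure.*

*Proof.* We run Hopf's argument inside the level sets of $\theta$. Let $M_0$ be the set of full measure in (P1). Choose a compact set $\Lambda\subset M_0\cap\operatorname{int}B$ of positive measure inside a Pesin block. We may assume that for every $q\in\Lambda$ the preceding conclusions hold, and that almost every point of $W^u_{\rm loc}(q)$ lies in $M_0$.

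Pick $q_0$ in the support of $\mu|_\Lambda$. Replace $(t,z)$ by affine coordinates $(u,v)$ centred at $q_0$, with axes $E^u(q_0)$ and $E^s(q_0)$. For small $\delta>0$, call a $C^1$ function on $[-\delta,\delta]$ *admissible* if its modulus is less than $\delta/2$ and its derivative has modulus less than $1/10$. Take $\delta$ small, and then restrict $\Lambda$ to a much smaller neighbourhood of $q_0$. By (P3), the unstable curves of points of $\Lambda$ cross the square $|u|,|v|\le\delta$ as admissible graphs over $u$. The stable curves cross it as admissible graphs over $v$.

For admissible $\Gamma$ and $q\in\Lambda$, the stable curve of $q$ meets the surface $\{v=\Gamma(u)\}$ in exactly one point. Let $u_\Gamma(q)$ be its $u$-coordinate. It depends continuously on $\Gamma$. Write $\Lambda_\theta$ for the slice of $\Lambda$ at $\theta$.

First let $\Gamma$ be a polynomial with rational coefficients. Apply (P3) to the holonomies from the planes $\{v=\text{const}\}$ to this surface, and integrate over $v$. The image of $\mathrm{Leb}|_\Lambda$ under $(\theta,u_\Gamma)$ is then at most $C\,d\theta\,du$, with $C$ independent of $\Gamma$. So for almost every $\theta$, and simultaneously for all these countably many $\Gamma$,
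$$(u_\Gamma)_*(\mathrm{area}|_{\Lambda_\theta})\le C\,du.\tag{11}$$
This inequality passes to weak limits. For the same $\theta$, it therefore holds for every admissible $\Gamma$.

Fix such a $\theta$ with $\Lambda_\theta$ of positive area. Take $q\in\Lambda_\theta$, and let $\Gamma$ describe its unstable curve. Almost every point of this curve lies in $M_0$. By (11), the stable curve of almost every $q'\in\Lambda_\theta$ meets it at a point of $M_0$. Then (P1) gives $\pi(q')=\pi(q)$. So $\pi$ is almost everywhere constant on $\Lambda_\theta$, and the lemma follows. ∎

**The K-property.** Suppose the Pinsker factor is nontrivial. Being ergodic, it is either aperiodic or a cyclic permutation of $p\ge2$ points. In the aperiodic case put $p=2$. In both cases, the fixed points of $f_0^{1+jp}$ have measure zero for every $j\in\mathbb Z$. Consider
$$E=\bigl\{(\theta,w,w')\in\mathbb T\times\tilde A\times\tilde A:\ \pi\Pi(\theta,w')=f_0^{jp}\,\pi\Pi(\theta,w)\text{ for some }j\in\mathbb Z\bigr\}.$$

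Translating $w$ by $(1,0)$ applies $f_0$ to $\pi\Pi(\theta,w)$. So $E$ descends to $\mathbb T\times A_p\times A_p$. It is $\mathbf F_p$-invariant by Lemma 2, and it has positive measure by Lemma 7. By ergodicity it has full measure.

Thus, for almost every $(\theta,w,w')$, both this point and $(\theta,w,w'+(1,0))$ belong to $E$. It follows that $\pi\Pi(\theta,w)$ is almost always fixed by some $f_0^{1+jp}$. This is a contradiction, because $\Pi$ pulls null sets back to null sets.

So the Pinsker factor is trivial, and **$f$ has the K-property.** ∎

## 7. Proof of the Theorem for $d>3$

Replace $\mathcal N$ by $\mathcal N\times\mathbb T^{d-3}$, with new coordinate $\vartheta$. Repeated use of polar coordinates shows that $\mathbb R^d$ contains an open set of full measure diffeomorphic to $\mathbb T^{d-1}\times\mathbb R$. So §3.1 applies.

Enlarge each $\zeta_J$ by an independent vector $\kappa_J$, uniform in $[0,1]^{d-3}$, and put $\kappa(\theta)=\sum_J\eta_J(\theta)\kappa_J$. Add to $X_0$ the field
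$$\rho\,b'(s-3)\,\kappa(\Theta_*(x))\cdot\partial_\vartheta.$$
It is divergence-free, and it is flat by the estimate in §3.3. Keep $\Omega$ and $g$ as before, with $g$ fixing $\vartheta$. Lemma 2 now holds with return map
$$(\theta,\vartheta,w)\mapsto(T\theta,\ \vartheta+\kappa(\theta),\ S_\theta w).$$
This still has $T$ as a factor. The maps $S_\theta$ are the same, so §4 is unchanged.

In §5, take $\mathcal A=\mathbb T^{d-3}\times A_p\times A_p$, with $\mathbf S_\theta$ translating the first factor by $\kappa(\theta)$. For $\theta\in J$, the variable $\kappa_J$ resamples $\vartheta$ exactly uniformly. The limiting kernel in Lemma 5 is therefore still $k(z,Z)k(z',Z')$. Lemma 5 and Proposition 6 hold with the same proofs.

In §6, the return map preserves $d\theta$, and it preserves $d\vartheta$ on $\ker d\theta$. The recurrence argument again shows that $E^s$ and $E^u$ are lines spanning the $(t,z)$-plane. The rest of §6 applies with $(\theta,\vartheta)$ in place of $\theta$. ∎

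## References

* [A] A. Avila, *On the spectrum and Lyapunov exponent of limit periodic Schrödinger operators*, Comm. Math. Phys. 288 (2009).
* [BP] L. Barreira, Ya. Pesin, *Nonuniform Hyperbolicity*, Cambridge University Press, 2007.
* [BXY] A. Blumenthal, J. Xue, L.-S. Young, *Lyapunov exponents for random perturbations of some area-preserving maps including the standard map*, Ann. of Math. 185 (2017).
* [C] V. Chulaevsky, *Anderson localization for generic deterministic operators*, J. Funct. Anal. 262 (2012).
* [DKR] D. Dolgopyat, A. Kanigowski, F. Rodriguez Hertz, *Exponential mixing implies Bernoulli*, Ann. of Math. 199 (2024).
* [D] M. Doucette, *The Bernoulli property for $PSL_2\mathbb R$ skew products over exponentially mixing base*, arXiv:2609.08017.
* [F] J. Feldman, *New K-automorphisms and a problem of Kakutani*, Israel J. Math. 24 (1976).
* [GS] R. Greene, K. Shiohama, *Diffeomorphisms and volume-preserving embeddings of noncompact manifolds*, Trans. Amer. Math. Soc. 255 (1979).
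* [KRV] A. Kanigowski, F. Rodriguez Hertz, K. Vinhage, *On the non-equivalence of the Bernoulli and K properties in dimension four*, J. Mod. Dyn. 13 (2018); arXiv:1612.02754.
* [K1] A. Katok, *Bernoulli diffeomorphisms on surfaces*, Ann. of Math. 110 (1979).
* [K2] A. Katok, *Smooth non-Bernoulli K-automorphisms*, Invent. Math. 61 (1980).
* [LY] F. Ledrappier, L.-S. Young, *The metric entropy of diffeomorphisms, Part I*, Ann. of Math. 122 (1985).
* [M] J. Moser, *On the volume elements on a manifold*, Trans. Amer. Math. Soc. 120 (1965).
* [N] M. Nowak, *Bernoullicity of some skew products with hyperbolic base and Kochergin flow in the fiber*, arXiv:2601.17630.
* [O] D. Ornstein, *An example of a Kolmogorov automorphism that is not a Bernoulli shift*, Adv. Math. 10 (1973).
* [ORW] D. Ornstein, D. Rudolph, B. Weiss, *Equivalence of measure preserving transformations*, Mem. Amer. Math. Soc. 37 (1982), no. 262.
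* [P1] Ya. Pesin, *Families of invariant manifolds corresponding to nonzero characteristic exponents*, Math. USSR-Izv. 10 (1976).
* [P2] Ya. Pesin, *Characteristic Lyapunov exponents and smooth ergodic theory*, Russian Math. Surveys 32 (1977).
* [Po] G. Ponce, *Ergodic properties of partially hyperbolic diffeomorphisms with topological neutral center*, arXiv:1906.05396.
* [PTV] G. Ponce, A. Tahzibi, R. Varão, *On the Bernoulli property for certain partially hyperbolic diffeomorphisms*, Adv. Math. 329 (2018); arXiv:1603.08605.
* [R] D. Rudolph, *Asymptotically Brownian skew products give non-loosely Bernoulli K-automorphisms*, Invent. Math. 91 (1988).
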